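\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defin}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\WW}{\mathbb W}
\newcommand{\Duh}{\mathcal D}
\newcommand{\Cou}{\mathcal C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tq}{\tilde q}
\newcommand{\tr}{\tilde r}
\newcommand{\eps}{\varepsilon}
\newcommand{\proofstep}[1]{\par\medskip\noindent\textbf{#1.}\par\nobreak\smallskip}

\title{The range of the inhomogeneous Strichartz estimates\\
for the Schr\"odinger equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

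\begin{document}
\maketitle

\begin{abstract}
We determine all inhomogeneous Strichartz estimates with finite time
exponents for the Schr\"odinger equation on $\RR^2$. The new estimates
are those with one infinite spatial exponent, which the theorems of
Foschi and Vilela leave undecided. In particular, the Duhamel integral
of a source in $L^{4/3}_{t,x}$ belongs to $L^2_tL^\infty_x$, although
a free solution with $L^2$ data need not. No symmetry and no angular
averaging are required.

The proof studies the wave emitted by a source in $L^\infty_tL^1_x$,
such as a point moving along an arbitrary path. Its mass cannot be
bounded, but the divergence comes only from wave packets of small
amplitude. A bilinear estimate, obtained from the one-dimensional
propagator on rays leaving the source, shows that these packets carry
little mass where the wave is large.
\end{abstract}

\tableofcontents

\section{Introduction}

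Strichartz estimates control solutions of the linear Schr\"odinger
equation in the spaces $L^q_tL^r_x$. For free solutions with $L^2$ data
the valid exponents are known in every dimension
\cite{Str77,GV85,Yaj87,KT98,MS98}. The contribution of a source term
obeys a larger family of estimates \cite{CW92,Kat94}. Foschi~\cite{Fos05}
and Vilela~\cite{Vil07} set out to identify this family, and found
necessary conditions and sufficient conditions which do not match. In
the plane, their sufficient conditions require both spatial exponents
to be finite.

The excluded exponents are those at which the homogeneous theory
fails. Montgomery-Smith~\cite{MS98} disproved the endpoint estimate
\begin{equation}\label{eq:forbidden}
\|e^{it\Delta}f\|_{L^2_tL^\infty_x(\RR\times\RR^2)}\lesssim\|f\|_{L^2}.
\end{equation}
Tao~\cite{Tao00} and Stefanov~\cite{Ste01} recovered it for radial
functions. In the radial class Tao also proved the \emph{half-endpoint}
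estimates, which bound the Duhamel integral in $L^2_tL^\infty_x$ by a
non-endpoint dual Strichartz norm of the source. To our knowledge it
has remained open whether, for general sources, any estimate with
finite time exponents and an infinite spatial exponent is true. We
prove that all those allowed by the necessary conditions are true.

We write $U(t)=e^{it\Delta}$ for convolution on $\RR^2$ with
\[
K_t(x)=\frac1{4\pi it}\,e^{i|x|^2/4t},
\qquad\text{and}\qquad
\Duh F(t)=\int_{-\infty}^tU(t-s)F(s)\dd s .
\]
Thus $-i\Duh F$ is the retarded solution of $i\partial_tu+\Delta u=F$.

\begin{defin}[Inhomogeneous estimates]
A \emph{source} is a bounded, measurable, compactly supported function
on $\RR\times\RR^2$. The inhomogeneous estimate with exponents
$(q,r;\tq,\tr)$ is the assertion that
\begin{equation}\label{eq:inhom}
\|\Duh F\|_{L^q_tL^r_x}\le C\|F\|_{L^{\tq'}_tL^{\tr'}_x}
\end{equation}
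for every source $F$, with $C$ independent of $F$.
\end{defin}

\subsection{Main results}

\begin{theo}[The range in two dimensions]\label{thm:main}
Let $1\le q,\tq<\infty$ and $1\le r,\tr\le\infty$. The estimate
\eqref{eq:inhom} holds if and only if
\begin{gather}
\frac1q+\frac1{\tq}=1-\frac1r-\frac1{\tr},\label{eq:scaling}\\
\frac1q<1-\frac2r,\qquad\frac1{\tq}<1-\frac2{\tr},\label{eq:acceptable}\\
(r,\tr)\ne(\infty,\infty).\label{eq:notboth}
\end{gather}
\end{theo}

The new assertion is sufficiency when exactly one of $r,\tr$ is
infinite. The necessity of \eqref{eq:scaling} and
\eqref{eq:acceptable}, and their sufficiency for $r,\tr<\infty$, are
in \cite{Fos05,Vil07}. The failure at $(2,\infty;2,\infty)$ is in
\cite{Tao00}. These parts take only a few more lines, so we prove the
whole statement.

Specializing to the endpoint pair $(2,\infty)$ gives the half-endpoint
estimates.

\begin{cor}[Half-endpoint estimates]\label{cor:half}
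Let $2<r<\infty$ and $1/q+1/r=1/2$. Then
\[
\|\Duh F\|_{L^2_tL^\infty_x}\lesssim\|F\|_{L^{q'}_tL^{r'}_x},
\qquad
\|\Duh F\|_{L^q_tL^r_x}\lesssim\|F\|_{L^2_tL^1_x}.
\]
\end{cor}

For example, a solution $u\in C_tL^2_x\cap L^4_{t,x}$ of the cubic
equation $i\partial_tu+\Delta u=\pm|u|^2u$ satisfies
\[
\|u-U(t)u(0)\|_{L^2_tL^\infty_x}\lesssim\|u\|_{L^4_{t,x}}^3 .
\]
Any failure of $u$ to lie in $L^2_tL^\infty_x$ is therefore due to its
linear part. The second estimate gives uniqueness for scaling-critical
potentials without an auxiliary Strichartz bound.

\begin{cor}[Square integrable potentials]\label{cor:unique}
Let $V\in L^2((0,T)\times\RR^2)$ and $\psi_0\in L^2(\RR^2)$. There is
at most one $\psi\in L^\infty((0,T);L^2)$ satisfying
\[
\psi(t)=U(t)\psi_0-i\int_0^tU(t-s)V(s)\psi(s)\dd s
\quad\text{in }H^{-2}(\RR^2).
\]
\end{cor}

\begin{remark}[Dispersion alone is not enough]\label{rem:hyperbolic}
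The results of \cite{KT98,Fos05} use only conservation of the $L^2$
norm and the bound $|K_t|\lesssim|t|^{-1}$. These two facts do not
imply the new estimates. Both hold with $\partial_1^2-\partial_2^2$ in
place of $\Delta$, and the kernel is then
$(4\pi|t|)^{-1}e^{i(x_1^2-x_2^2)/4t}$. For $2\le t\le4$, the wave
generated by $\mathbf1_{[0,1]}(s)\delta_0(y)$ is bounded below in
modulus on $\{|x_1^2-x_2^2|\le1\}$, a set of infinite area.
Approximating $\delta_0$ and using Fatou's lemma, we see that this
equation has no estimate with $\tr=\infty$ and $r<\infty$.
\end{remark}

\begin{remark}[Infinite time exponents]
Foschi calls $(q,r)$ \emph{acceptable} if $q<\infty$ and $1/q<1-2/r$,
or if $(q,r)=(\infty,2)$. When one pair is $(\infty,2)$,
\eqref{eq:inhom} is equivalent to the homogeneous estimate for the
other pair. Hence Theorem~\ref{thm:main} and the classical theory
decide \eqref{eq:inhom} for all acceptable pairs. The remaining cases
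with an infinite time exponent amount to bounds for $U(t)f$ with
$f\in L^p$, $p\ne2$. We do not treat them. In particular, we do not
decide whether $\|U(t)f\|_{L^p_tL^\infty_x}\lesssim\|f\|_{L^p}$ for
$1<p<2$.
\end{remark}

\subsection{Main ideas of the proof}

Duality and a decomposition in time reduce the new estimates to a
local problem. The source acts for $0\le s\le1$ and satisfies
$\|F(s)\|_{L^1}\le1$. We must bound
\[
u(t)=\int_0^1U(t-s)F(s)\dd s,\qquad 2\le t\le4,
\]
in $L^r_x$ for every $r>2$. This wave is bounded. A bound for its
$L^2$ norm would finish the proof by interpolation, but no such bound
holds; this is the obstruction behind \eqref{eq:forbidden}. We show
instead that little mass lies where $|u|$ is large.

\subsubsection*{Sorting wave packets by amplitude}

Expand $u$ in wave packets of unit width, and let $u_h$ collect those
whose coefficient has size about $h$. A sum of $n$ packets satisfies
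\eqref{eq:forbidden} on $[0,1]$ with a loss of only $n^\eps$, wherever
the packets lie in phase space. By duality,
\begin{equation}\label{eq:intro-mass}
\|u_h(t)\|_{L^2}^2\lesssim h^{-\eps}.
\end{equation}
Any positive power of $h$ would make these contributions summable over
dyadic $h$.

\subsubsection*{A bilinear estimate}

We obtain that power by using $|u|^2$ as a weight. For every free
solution $v$ we prove
\begin{equation}\label{eq:intro-bilinear}
\int_2^4\!\!\int|u|^2|v|^2\dd x\dd t
\lesssim\int_0^1\sup_y\int\frac{|v(s,x)|^2}{|x-y|}\dd x\dd s .
\end{equation}
Expanding $|u|^2$ produces pairs of source points. A Galilean
transformation places both points of a pair on the time axis. Their
contribution can then be computed exactly in terms of the
one-dimensional propagator on rays from that axis. The resulting
singularity is $|s-s'|^{-1/2}$, which is integrable. The singularity
$|s-s'|^{-1}$ that appears in the $L^2$ norm of $u$ is not.

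\subsubsection*{Separation of many packets}

The right side of \eqref{eq:intro-bilinear} measures the concentration
of $v$ in space. Many distinct packets cannot stay together for long,
so for $v=u_h$ it is $O(h^{1/50})$. With \eqref{eq:intro-mass} and
H\"older's inequality, this gives a positive power of $h$ for each
weight $|u|^{r-2}$, $r>2$. Summing in $h$ bounds $\iint|u|^r$.

\subsection{Related work}

Estimates outside the admissible range first appeared in the work of
Cazenave and Weissler~\cite{CW92} and Kato~\cite{Kat94}.
Foschi~\cite{Fos05} and Vilela~\cite{Vil07} extended them by the
method of Keel and Tao~\cite{KT98}. Foschi lists the remaining gaps in
\cite[Section~7]{Fos05}, and asks whether the inhomogeneous operator
has a smoothing property beyond those given by conservation and
dispersion. By Remark~\ref{rem:hyperbolic}, Theorem~\ref{thm:main}
exhibits such a property in the plane. Further estimates and
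necessary conditions are due to Taggart~\cite{Tag10},
Koh~\cite{Koh11}, Koh and Seo~\cite{KS16}, and Bez, Cunanan and
Lee~\cite{BCL20}. Lee and Seo~\cite{LS14} consider the reversed order
of integration. The present paper does not address dimensions three
and higher.

The closest positive results at $r=\infty$ are the radial and
spherically averaged estimates of \cite{Tao00,Ste01}. On the negative
side, \eqref{eq:forbidden} fails even with $\mathrm{BMO}$ in place of
$L^\infty$ \cite{MS98}, and so does a bilinear variant \cite{Tao06}.

Several of our tools are standard. The passage from local to global
estimates follows \cite{KT98,Fos05}, with Bourgain's summation
argument \cite{Bou85} used as in \cite{BCL20}. Grouping packets into
distant clusters resembles Tao's $\eps$-removal argument \cite{Tao99},
and counting pairs of overlapping tubes goes back to
C\'ordoba~\cite{Cor77}. Exact formulas for the $L^2$ norm of a product
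of two free solutions were found by Ozawa and Tsutsumi~\cite{OT98} and
by Planchon and Vega~\cite{PV09}, who also reduce to one dimension.
Estimate \eqref{eq:intro-bilinear} is related to these formulas, but
it does not involve the mass of $u$.

\subsection{Organization of the paper}

Section~\ref{sec:local} states the local estimate and derives the main
results from it. Section~\ref{sec:tools} introduces the wave packets.
The bilinear estimate is proved in Section~\ref{sec:bilinear}, and two
bounds for finite sums of packets in Section~\ref{sec:packets}.
Section~\ref{sec:proof} combines them. The routine facts about wave
packets are verified in Appendix~\ref{app:elementary}.

\subsection{Notation}

Spatial integrals are over $\RR^2$ unless a domain is shown. We set
$\widehat f(\xi)=\int e^{-ix\cdot\xi}f\dd x$,
$\langle f,g\rangle=\int f\bar g\dd x$ and
$\langle x\rangle=(1+|x|^2)^{1/2}$. A prime on an exponent denotes the
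conjugate exponent. Implicit constants may depend on the exponents and
on $\eps$. The source and observation intervals are
\[
I=[0,1],\qquad J=[2,4].
\]
A \emph{free solution} is a function $v(t)=U(t)v_0$ with $v_0$ in the
Schwartz class. We use the classical estimate \cite{GV85,Yaj87,KT98}
\begin{equation}\label{eq:strichartz}
\|U(t)f\|_{L^m_tL^p_x}\lesssim\|f\|_{L^2},
\qquad\frac1m+\frac1p=\frac12,\quad2\le p<\infty .
\end{equation}

\section{The local estimate and proof of the main results}\label{sec:local}

\subsection{The local estimate}

For a source $F$ put
\[
SF(t)=\int_IU(t-s)F(s)\dd s .
\]

\begin{prop}[Local estimate]\label{prop:local}
Let $2<r<\infty$, $1\le q<\infty$ and $r'<a<\infty$. Then
\begin{equation}\label{eq:local}
\|SF\|_{L^q(J;L^r)}\lesssim\|F\|_{L^a(I;L^1)} .
\end{equation}
\end{prop}

Sections~\ref{sec:tools}--\ref{sec:proof} contain the proof. We assume
the proposition for the rest of this section.

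\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
By duality, \eqref{eq:inhom} is equivalent to the bound
\[
|B(F,G)|\le C\|F\|_{L^{\tq'}_tL^{\tr'}_x}\|G\|_{L^{q'}_tL^{r'}_x},
\qquad B(F,G)=\iint G\,\Duh F\dd x\dd t,
\]
for all sources $F,G$. Since $K_t$ is even in $x$, we have
$B(F,G)=B(\check G,\check F)$, where $\check F(t)=F(-t)$. The validity
of \eqref{eq:inhom} is thus unchanged when $(q,r)$ and $(\tq,\tr)$ are
exchanged.

\proofstep{Step 1: Necessity}
Replacing $F$ by $F(\lambda t,\lambda^{1/2}x)$, $\lambda>0$, gives
\eqref{eq:scaling}. Next take $F(s,y)=\mathbf1_I(s)f(y)$ with
$f\in C_c^\infty$ and $\int f=1$. For large $t$ and $|x|\le t$,
expansion of the phase of $K_{t-s}(x-y)$ gives
\[
\Duh F(t,x)=K_t(x)\Bigl(\widehat f(\xi)\int_0^1e^{is|\xi|^2}\dd s
+O(t^{-1})\Bigr),\qquad\xi=\frac x{2t}.
\]
Hence $|\Duh F|\gtrsim t^{-1}$ on $\{|x|\le ct\}$ for some $c>0$, and
$\|\Duh F(t)\|_{L^r}\gtrsim t^{-(1-2/r)}$. As $q<\infty$, the first
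inequality in \eqref{eq:acceptable} follows. The second follows by
symmetry.

Finally, suppose that \eqref{eq:inhom} holds with $r=\tr=\infty$. By
truncation in $y$ it applies to
$F(s,y)=\mathbf1_I(s)(4\pi\eps)^{-1}e^{-|y|^2/4\eps}$, whose
$L^{\tq'}_tL^1_x$ norm is one. For $1/2\le t\le1$ and small $\eps$,
\[
\|\Duh F(t)\|_{L^\infty}\ge|\Duh F(t,0)|
=\frac1{4\pi}\Bigl|\int_0^t\frac{\dd\sigma}{\eps+i\sigma}\Bigr|
\gtrsim\log\frac1\eps .
\]
This contradiction proves \eqref{eq:notboth}.

\proofstep{Step 2: Local estimates for general spatial exponents}
Assume \eqref{eq:scaling}--\eqref{eq:notboth}. By symmetry we may
suppose that $r\le\tr$, so that $2<r<\infty$. We keep $r,\tr$ fixed
and claim that
\begin{equation}\label{eq:local-general}
\|SF\|_{L^q(J;L^r)}\lesssim\|F\|_{L^{\tq'}(I;L^{\tr'})}
\qquad\text{whenever}\quad
0<\frac1q\le1,\quad\frac1r-\frac1{\tr}<\frac1{\tq}<1 .
\end{equation}
For $\tr=\infty$ this is Proposition~\ref{prop:local}. For $\tr=r$ it
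follows from H\"older's inequality and the dispersive bound
\begin{equation}\label{eq:dispersive}
\|SF\|_{L^q(J;L^r)}\lesssim\|F\|_{L^1(I;L^{r'})}.
\end{equation}
In the other cases put $\theta=r/\tr\in(0,1)$. Interpolating
\eqref{eq:local} and \eqref{eq:dispersive} by the Riesz--Thorin
theorem for mixed norms \cite{BP61} gives \eqref{eq:local-general}
with $1/\tq=(1-\theta)/a'$. This number tends to $1/r-1/\tr$ as
$a\downarrow r'$. Larger values of $1/\tq$ follow from H\"older's
inequality on $I$.

\proofstep{Step 3: Decomposition in time}
Put $\kappa=1-1/r-1/\tr\in(0,1)$. Under \eqref{eq:scaling}, the
inequality $1/q<1-2/r$ is equivalent to $1/\tq>1/r-1/\tr$. It is
therefore enough to prove \eqref{eq:inhom} on the open segment
\[
\Sigma=\Bigl\{\Bigl(\frac1q,\frac1{\tq}\Bigr):
\frac1q+\frac1{\tq}=\kappa,\quad\frac1q>0,\quad
\frac1{\tq}>\frac1r-\frac1{\tr}\Bigr\}.
\]
Up to a null set, $\{(s,t):s<t\}$ is the disjoint union of the squares
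$A\times A'$, where $A,A'$ are nonadjacent dyadic intervals of equal
length with adjacent parents, and $A$ lies to the left of $A'$. Let
$\Duh_j$ be the part of $\Duh$ coming from squares of side $2^j$. A
time translation and a parabolic dilation take $A$ to $I$ and $A'$
into $J$. Each interval occurs in boundedly many squares. Hence
\eqref{eq:local-general} gives
\begin{equation}\label{eq:dyadic}
\|\Duh_jF\|_{L^q_tL^r_x}
\lesssim2^{j(1/q+1/\tq-\kappa)}\|F\|_{L^{\tq'}_tL^{\tr'}_x}
\end{equation}
for the exponents in \eqref{eq:local-general} which also satisfy
$\tq'\le q$.

\proofstep{Step 4: Summation}
Fix a point of $\Sigma$ and normalize
$\|F\|_{L^{\tq'}_tL^{\tr'}_x}=1$. Since $\kappa<1$, for small
$\delta>0$ we can use \eqref{eq:dyadic} with $q$ replaced by $q_\pm$,
where $1/q_\pm=1/q\pm\delta$. Given $\alpha>0$, choose $j_0$ with
$2^{j_0}\sim\alpha^{-q}$. Use $q_+$ for $j\le j_0$ and $q_-$ for
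$j>j_0$. Chebyshev's inequality gives
\begin{equation}\label{eq:weak}
\bigl|\{t:\|\Duh F(t)\|_{L^r}>\alpha\}\bigr|
\lesssim\Bigl(\frac{2^{j_0\delta}}\alpha\Bigr)^{q_+}
+\Bigl(\frac{2^{-j_0\delta}}\alpha\Bigr)^{q_-}
\lesssim\alpha^{-q}.
\end{equation}

To obtain the strong estimate we may assume, by density, that
$s\mapsto F(s)$ takes finitely many values. Put
$\Theta(s)=F(s)/\|F(s)\|_{L^{\tr'}}$, with $\Theta(s)=0$ if $F(s)=0$.
By \eqref{eq:weak}, the sublinear operator
$g\mapsto\|\Duh(g\Theta)(\cdot)\|_{L^r}$, acting on simple functions
of time, is of weak type $(\tq',q)$ at every point of $\Sigma$. The
constants do not depend on $\Theta$. The segment is open and $\tq'<q$
on it, so the Marcinkiewicz theorem gives strong type at every point.
Taking $g(s)=\|F(s)\|_{L^{\tr'}}$ proves \eqref{eq:inhom}.
\end{proof}

The exponents $\tq',\tr'$ are finite throughout the range of the
theorem. The estimates therefore extend by density to all of
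$L^{\tq'}_tL^{\tr'}_x$. If $F$ has bounded support in time, the
extension agrees with the Duhamel integral in $H^{-2}$, because
$L^{\tr'}\subset H^{-2}$.

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:half}]
The pairs $(2,\infty)$ and $(q,r)$ satisfy
\eqref{eq:scaling}--\eqref{eq:notboth}, in either order.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unique}]
By linearity we may take $\psi_0=0$. Since $V\psi\in L^2_tL^1_x$,
Corollary~\ref{cor:half} gives $\psi\in L^4_{t,x}$. Suppose that $\psi$
vanishes before time $t_0$. The estimate with exponents $(4,4;4,4)$
yields
\[
\|\psi\|_{L^4((t_0,t_1)\times\RR^2)}
\le C\|V\|_{L^2((t_0,t_1)\times\RR^2)}\|\psi\|_{L^4((t_0,t_1)\times\RR^2)} .
\]
Split $(0,T)$ into finitely many intervals on which
$C\|V\|_{L^2}\le1/2$. Then $\psi$ vanishes on each of them in turn.
\end{proof}

\section{Preliminaries}\label{sec:tools}

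Fix $\varphi$ with $\widehat\varphi\in C_c^\infty((-1,1)^2)$ and
$\sum_{k\in\ZZ^2}|\widehat\varphi(\xi-k)|^2=1$. For
$T=(j,k)\in\ZZ^2\times\ZZ^2$, define the wave packet $\phi_T$ and its
central line by
\[
\phi_T(t)=U(t)\bigl[e^{ik\cdot(x-j)}\varphi(x-j)\bigr],
\qquad\ell_T(t)=j+2tk .
\]
The spatial Fourier transform of $\phi_T(t)$ is supported in
$k+(-1,1)^2$. We localize with the weights
\[
w(x)=\langle x\rangle^{-3},\qquad w_T(t,x)=w(x-\ell_T(t)).
\]

\begin{lem}[Wave packets]\label{lem:packets}
For $f\in L^2$, the coefficients $a_T=\langle f,\phi_T(0)\rangle$ satisfy
\begin{equation}\label{eq:frame}
\sum_T|a_T|^2=\|f\|_{L^2}^2,\qquad U(t)f=\sum_Ta_T\phi_T(t),
\end{equation}
with unconditional convergence in $L^2$. For $s\in I$,
\begin{equation}\label{eq:decay}
|\phi_T(s,x)|\lesssim w_T(s,x).
\end{equation}
If $v=\sum_Tc_T\phi_T$ is a finite sum, then for $t\in\RR$, $s\in I$
and $y\in\RR^2$,
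\begin{equation}\label{eq:orthogonality}
\|v(t)\|_{L^2}^2\le\sum_T|c_T|^2,\qquad
\int_{B(y,1)}|v(s)|^2\dd x\lesssim\sum_T|c_T|^2w_T(s,y).
\end{equation}
\end{lem}

\begin{lem}[Overlap of two packets]\label{lem:overlap}
For $T,T'\in\ZZ^4$,
\begin{equation}\label{eq:overlap}
\int_I\sup_x\,w_T(s,x)w_{T'}(s,x)\dd s\lesssim\langle T-T'\rangle^{-1}.
\end{equation}
\end{lem}

Both lemmas are proved in Appendix~\ref{app:elementary}.

\section{The bilinear estimate}\label{sec:bilinear}

\subsection{Setting and statement}

We measure the concentration of a free solution $v$ by
\[
\Cou_v(s)=\sup_{y\in\RR^2}\int\frac{|v(s,x)|^2}{|x-y|}\dd x .
\]

\begin{prop}[Bilinear estimate]\label{prop:bilinear}
Let $F$ be a source with $\|F(s)\|_{L^1}\le1$ for $s\in I$. For every
free solution $v$,
\begin{equation}\label{eq:bilinear}
\int_J\int|SF|^2|v|^2\dd x\dd t\lesssim\int_I\Cou_v(s)\dd s .
\end{equation}
\end{prop}

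Fix a nonnegative $\chi\in C_c^\infty((3/2,5))$ equal to one on $J$.
For $s,s'\in I$ and $y,y'\in\RR^2$, set
\[
\Lambda(s,y;s',y')=\iint\chi(t)\,|v(t,x)|^2\,
\overline{K_{t-s}(x-y)}\,K_{t-s'}(x-y')\dd x\dd t .
\]
The kernels are bounded on the support of $\chi$, so this integral
converges absolutely.

\subsection{The contribution of two source points}

\begin{lem}[Two source points]\label{lem:two-points}
If $s\ne s'$, then uniformly in $y,y'$,
\begin{equation}\label{eq:two-points}
|\Lambda(s,y;s',y')|\lesssim
\frac{\Cou_v(s)^{1/2}\,\Cou_v(s')^{1/2}}{|s-s'|^{1/2}} .
\end{equation}
\end{lem}

\begin{proof}
Exchanging the two points conjugates $\Lambda$, so we may assume that
$\sigma=s'-s>0$.

\proofstep{Step 1: A Galilean transformation}
Let $\ell(t)=x_0+2t\xi$ be the line with $\ell(s)=y$ and
$\ell(s')=y'$. The function
\[
\tilde v(t,x)=e^{-i(x\cdot\xi+t|\xi|^2)}v(t,x+\ell(t))
\]
is a free solution with $\Cou_{\tilde v}=\Cou_v$. Moreover,
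\[
K_{t-s}(x+\ell(t)-y)=K_{t-s}(x)\,e^{i(x\cdot\xi+(t-s)|\xi|^2)},
\]
and the same holds for $(s',y')$. Substituting $x+\ell(t)$ for $x$
therefore turns $\Lambda$ into the corresponding integral for
$\tilde v$ with $y=y'=0$, multiplied by $e^{-i\sigma|\xi|^2}$. From now
on $y=y'=0$.

\proofstep{Step 2: The spatial integral}
Fix $t$ in the support of $\chi$ and put
\[
\Phi_s(z)=e^{i(t-s)|z|^2/4}\,v\bigl(s,(t-s)z\bigr).
\]
Expand the square in $v(t)=K_{t-s}*v(s)$ and rescale the variable of
integration by $t-s$. This gives
$v(t,x)=(t-s)^2K_{t-s}(x)\widehat{\Phi_s}(x/2)$, and so
\[
v(t,x)\,\overline{K_{t-s}(x)}=(4\pi)^{-2}\,\widehat{\Phi_s}(x/2).
\]
We use this identity for both $s$ and $s'$. Plancherel's theorem yields
\begin{equation}\label{eq:plancherel}
\Lambda=\frac1{(4\pi)^2}\iint\chi(t)\,e^{i\sigma|z|^2/4}\,
v\bigl(s,(t-s)z\bigr)\,\overline{v\bigl(s',(t-s')z\bigr)}\dd z\dd t .
\end{equation}

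\proofstep{Step 3: Passing to rays}
Write $z=\zeta\omega$ with $\zeta>0$ and $\omega\in\mathbb S^1$. The map
\[
(t,\zeta)\longmapsto(\rho,\rho')=\bigl((t-s)\zeta,\ (t-s')\zeta\bigr)
\]
is a bijection from $(s',\infty)\times(0,\infty)$ onto
$\{\rho>\rho'>0\}$. It satisfies $\rho-\rho'=\sigma\zeta$ and
$\mathrm d\rho\dd\rho'=\sigma\zeta\dd\zeta\dd t$.

To express the cutoff in the new variables, put
\[
\lambda(t)=\frac1\sigma\int_s^{s'}\frac{\dd\eta}{t-\eta}
=\frac1\sigma\log\frac\rho{\rho'} .
\]
This is a decreasing diffeomorphism from $(s',\infty)$ onto
$(0,\infty)$. On $[3/2,5]$,
\[
\tfrac15\le\lambda\le2,\qquad\tfrac1{25}\le-\lambda'\le4,
\qquad|\lambda''|\le16 .
\]
Let $b=\chi\circ\lambda^{-1}$, extended by zero to $\RR$. It is
supported in $[1/5,2]$ and bounded in $C^2$, uniformly in $s,s'$.
Hence $\|\widehat b\|_{L^1(\RR)}\lesssim1$. Formula
\eqref{eq:plancherel} becomes
\begin{equation}\label{eq:rays}
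\Lambda=\frac1{(4\pi)^2\sigma}\int_{\mathbb S^1}\int_0^\infty\!\!\int_0^\infty
b\Bigl(\frac1\sigma\log\frac\rho{\rho'}\Bigr)\,
e^{i(\rho-\rho')^2/4\sigma}\,v(s,\rho\omega)\,\overline{v(s',\rho'\omega)}
\dd\rho\dd\rho'\dd\omega .
\end{equation}

\proofstep{Step 4: The one-dimensional propagator}
Fourier inversion separates the variables in the cutoff:
\[
b\Bigl(\frac1\sigma\log\frac\rho{\rho'}\Bigr)
=\frac1{2\pi}\int_\RR\widehat b(\gamma)\,
\rho^{i\gamma/\sigma}\,(\rho')^{-i\gamma/\sigma}\dd\gamma .
\]
Since $v(s)$ and $v(s')$ are Schwartz functions, the integral in
$\gamma$ may be taken outside \eqref{eq:rays}. The Schr\"odinger
propagator on the line is unitary, so
\[
\Bigl|\iint_{\RR\times\RR}e^{i(\rho-\rho')^2/4\sigma}
f_1(\rho)\overline{f_2(\rho')}\dd\rho\dd\rho'\Bigr|
\le(4\pi\sigma)^{1/2}\|f_1\|_{L^2(\RR)}\|f_2\|_{L^2(\RR)} .
\]
Apply this to
$f_1(\rho)=\mathbf1_{\rho>0}\,\rho^{i\gamma/\sigma}v(s,\rho\omega)$ and
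$f_2(\rho)=\mathbf1_{\rho>0}\,\rho^{i\gamma/\sigma}v(s',\rho\omega)$.
The Cauchy--Schwarz inequality in $\omega$ then gives
\[
|\Lambda|\lesssim\sigma^{-1/2}
\Bigl(\int_{\mathbb S^1}\int_0^\infty|v(s,\rho\omega)|^2\dd\rho\dd\omega\Bigr)^{1/2}
\Bigl(\int_{\mathbb S^1}\int_0^\infty|v(s',\rho\omega)|^2\dd\rho\dd\omega\Bigr)^{1/2}.
\]
As $\mathrm d\rho\dd\omega=|x|^{-1}\mathrm dx$, this proves
\eqref{eq:two-points}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bilinear}}

\begin{proof}
We bound $\mathbf1_J$ by $\chi$ and expand $|SF|^2$. By Fubini's
theorem, Lemma~\ref{lem:two-points} and $\|F(s)\|_{L^1}\le1$, the left
side of \eqref{eq:bilinear} is at most
\[
\int_{(I\times\RR^2)^2}|F(s,y)|\,|F(s',y')|\,|\Lambda(s,y;s',y')|
\lesssim\int_I\int_I\frac{\Cou_v(s)+\Cou_v(s')}{|s-s'|^{1/2}}\dd s\dd s'
\lesssim\int_I\Cou_v(s)\dd s .\qedhere
\]
\end{proof}

\section{Finite sums of wave packets}\label{sec:packets}

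In this section $\WW\subset\ZZ^4$ is a set with $n\ge1$ elements and
\[
v=\sum_{T\in\WW}c_T\phi_T .
\]
A source in $L^1_x$ can emit at arbitrarily high frequencies. Our
bounds must therefore depend on $\WW$ only through $n$.

\subsection{The endpoint estimate with a small loss}

\begin{lem}[Endpoint bound]\label{lem:endpoint}
For every $\eps>0$,
\[
\|v\|_{L^2(I;L^\infty)}^2\lesssim n^\eps\sum_{T\in\WW}|c_T|^2 .
\]
\end{lem}

\begin{proof}
Join two points of $\WW$ if their distance is at most $n$. Let
$\WW_\beta$ be the connected components of this graph and $v_\beta$ the
corresponding parts of $v$. Each component has diameter at most $n^2$.
Thus $v_\beta(s)$ has Fourier support in a ball of radius $O(n^2)$.
Bernstein's inequality, \eqref{eq:strichartz} and
\eqref{eq:orthogonality} give, for $2<p<\infty$,
\[
\|v_\beta\|_{L^2(I;L^\infty)}^2
\lesssim n^{8/p}\|v_\beta\|_{L^2(I;L^p)}^2
\lesssim n^{8/p}\sum_{T\in\WW_\beta}|c_T|^2 .
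\]
Points of different components are more than $n$ apart. By
\eqref{eq:decay}, on $I\times\RR^2$ we have
\[
|v|^2\le\sum_\beta|v_\beta|^2
+C\sum_{|T-T'|>n}|c_T||c_{T'}|\,w_Tw_{T'} .
\]
Take the supremum in $x$ and integrate over $I$. By
Lemma~\ref{lem:overlap}, the last sum contributes at most
\[
\frac Cn\Bigl(\sum_{T\in\WW}|c_T|\Bigr)^2\le C\sum_{T\in\WW}|c_T|^2 .
\]
Choosing $p\ge8/\eps$ completes the proof.
\end{proof}

\subsection{Concentration}

If $|c_T|\le1$, the mass of $v$ is at most $n$. On average in time,
$\Cou_v$ is smaller than this by a power of $n$.

\begin{lem}[Concentration bound]\label{lem:concentration}
If $|c_T|\le1$ for all $T\in\WW$, then
\[
\int_I\Cou_v(s)\dd s\lesssim n^{79/80}.
\]
\end{lem}

\begin{proof}
We first count the packets near a point and then treat the singularity
of the weight.

\proofstep{Step 1: Mass in a unit ball}
Put $M(s)=\sup_y\sum_{T\in\WW}w_T(s,y)$. By \eqref{eq:orthogonality},
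the mass of $v(s)$ in any unit ball is $O(M(s))$.
Lemma~\ref{lem:overlap} gives
\[
\int_IM(s)^2\dd s\lesssim\sum_{T,T'\in\WW}\langle T-T'\rangle^{-1}.
\]
For fixed $T$, list the points $T'\in\WW$ by increasing distance from
$T$. They are distinct points of $\ZZ^4$, so the $l$th satisfies
$\langle T-T'\rangle\gtrsim l^{1/4}$. The double sum is therefore
$O(n^{7/4})$, and
\begin{equation}\label{eq:multiplicity}
\int_IM(s)\dd s\lesssim n^{7/8}.
\end{equation}

\proofstep{Step 2: Splitting the weight}
Let $0<\delta\le1$. Split the integral defining $\Cou_v(s)$ into the
regions $|x-y|<\delta$, $\delta\le|x-y|\le\delta^{-1}$ and
$|x-y|>\delta^{-1}$. On the first we use H\"older's inequality and
$\||x|^{-1}\|_{L^{3/2}(B(0,\delta))}\lesssim\delta^{1/3}$. On the
second the weight is at most $\delta^{-1}$, and the region is covered
by $O(\delta^{-2})$ unit balls. On the third the weight is at most
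$\delta$. Hence
\[
\Cou_v(s)\lesssim\delta^{1/3}\|v(s)\|_{L^6}^2+\delta^{-3}M(s)+\delta n .
\]
By \eqref{eq:strichartz} with $(m,p)=(3,6)$, we have
$\int_I\|v(s)\|_{L^6}^2\dd s\lesssim n$. With \eqref{eq:multiplicity},
\[
\int_I\Cou_v(s)\dd s\lesssim\delta^{1/3}n+\delta^{-3}n^{7/8}.
\]
Both terms equal $n^{79/80}$ when $\delta=n^{-3/80}$.
\end{proof}

\section{Summation and proof of Proposition~\ref{prop:local}}\label{sec:proof}

\subsection{Decomposition by amplitude}

Let $F$ be a source with
\begin{equation}\label{eq:normalization}
\|F(s)\|_{L^1}\le1\quad(s\in I),\qquad
\tau=\int_I\|F(s)\|_{L^1}\dd s\le1 .
\end{equation}
Put $u=SF$. Then $u(t)=U(t)f$ with $f=\int_IU(-s)F(s)\dd s\in L^2$.
Since $t-s\ge1$ for $t\in J$ and $s\in I$,
\begin{equation}\label{eq:sup}
|u|\le\tau\le1\quad\text{on }J\times\RR^2 .
\end{equation}
The wave packet coefficients of $f$ are
\[
a_T=\int_I\langle F(s),\phi_T(s)\rangle\dd s ,
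\]
and $|a_T|\lesssim1$ by \eqref{eq:decay}. For $h\in2^\ZZ$ define
\[
\WW_h=\{T:h/2<|a_T|\le h\},\qquad n_h=\#\WW_h,\qquad
u_h=\sum_{T\in\WW_h}a_T\phi_T .
\]
Each $\WW_h$ is finite, and it is empty unless $h\lesssim1$. By
\eqref{eq:frame}, $u(t)=\sum_hu_h(t)$ in $L^2$ for every $t$.

\begin{lem}[Packets of one amplitude]\label{lem:amplitude}
Under \eqref{eq:normalization}, for every $\eps>0$,
\begin{equation}\label{eq:amplitude}
\sup_t\|u_h(t)\|_{L^2}^2\lesssim h^{-\eps}\tau,
\qquad
\int_J\int|u|^2|u_h|^2\dd x\dd t\lesssim h^{1/50}.
\end{equation}
\end{lem}

\begin{proof}
Assume $n_h\ge1$ and put $m_h=\sum_{T\in\WW_h}|a_T|^2$, so that
$m_h\sim n_hh^2$. Since $\|F\|_{L^2(I;L^1)}^2\le\tau$,
Lemma~\ref{lem:endpoint} gives
\[
m_h=\int_I\langle F(s),u_h(s)\rangle\dd s
\le\tau^{1/2}\|u_h\|_{L^2(I;L^\infty)}
\lesssim(\tau n_h^\eps m_h)^{1/2}.
\]
Thus $n_hh^2\lesssim n_h^\eps\tau$ for every $\eps>0$. The choice
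$\eps=1/3$ gives $n_h\lesssim h^{-3}$. Inserting this bound and
renaming $\eps$, we obtain
\[
m_h\sim n_hh^2\lesssim h^{-\eps}\tau .
\]
The first estimate now follows from \eqref{eq:orthogonality}.

For the second, apply Proposition~\ref{prop:bilinear} and
Lemma~\ref{lem:concentration} to $v=h^{-1}u_h$:
\[
\int_J\int|u|^2|u_h|^2\dd x\dd t\lesssim h^2n_h^{79/80}
=h^{1/40}(n_hh^2)^{79/80}\lesssim h^{1/50}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}

\begin{proof}
Since $J$ is bounded, we may increase $q$. As $a>r'$, we choose $q>r$
so large that
\begin{equation}\label{eq:choice}
\gamma:=\frac1{r'}\Bigl(1-\frac rq\Bigr)>\frac1a .
\end{equation}

\proofstep{Step 1: Normalized sources}
Assume \eqref{eq:normalization}. We show that
\begin{equation}\label{eq:restricted}
\|u\|_{L^q(J;L^r)}\lesssim\tau^\gamma .
\end{equation}
Put $\nu=r/2-1>0$ and $N_h(t)=\||u(t)|^\nu u_h(t)\|_{L^2}$ for
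$t\in J$. The weight $|u(t)|^\nu$ is bounded, so
\begin{equation}\label{eq:triangle}
\|u(t)\|_{L^r}^{r/2}=\bigl\||u(t)|^\nu u(t)\bigr\|_{L^2}\le\sum_hN_h(t).
\end{equation}
By \eqref{eq:sup} and the first estimate in \eqref{eq:amplitude},
\begin{equation}\label{eq:N-sup}
\|N_h\|_{L^\infty(J)}\lesssim h^{-\eps}\tau^{(r-1)/2}
\qquad\text{for every }\eps>0 .
\end{equation}
Let $\nu_0=\min\{\nu,1\}$. Since $|u|\le1$, H\"older's inequality and
both estimates in \eqref{eq:amplitude} give
\begin{equation}\label{eq:N-two}
\|N_h\|_{L^2(J)}
\le\|uu_h\|_{L^2(J\times\RR^2)}^{\nu_0}\|u_h\|_{L^2(J\times\RR^2)}^{1-\nu_0}
\lesssim h^{\nu_0/200}.
\end{equation}
Put $\theta=r/q\in(0,1)$. From \eqref{eq:N-sup} and \eqref{eq:N-two},
\[
\|N_h\|_{L^{2/\theta}(J)}
\le\|N_h\|_{L^2(J)}^\theta\|N_h\|_{L^\infty(J)}^{1-\theta}
\lesssim h^{\theta\nu_0/200-\eps}\,\tau^{(1-\theta)(r-1)/2}.
\]
For $\eps=\theta\nu_0/400$ the right side is summable over dyadic
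$h\lesssim1$. Taking the $L^{2/\theta}(J)$ norm in \eqref{eq:triangle},
we obtain
\[
\|u\|_{L^q(J;L^r)}^{r/2}\lesssim\tau^{(1-\theta)(r-1)/2},
\]
which is \eqref{eq:restricted}.

\proofstep{Step 2: General sources}
Let $\|F\|_{L^a(I;L^1)}=1$. Partition $I$ into the sets
\[
E_0=\{s:\|F(s)\|_{L^1}\le1\},\qquad
E_l=\{s:2^{l-1}<\|F(s)\|_{L^1}\le2^l\}\quad(l\ge1).
\]
Chebyshev's inequality gives $|E_l|\lesssim2^{-la}$. The source
$2^{-l}\mathbf1_{E_l}F$ satisfies \eqref{eq:normalization} with
$\tau\le|E_l|$. By \eqref{eq:restricted} and \eqref{eq:choice},
\[
\|SF\|_{L^q(J;L^r)}\lesssim\sum_{l\ge0}2^{l(1-a\gamma)}\lesssim1 .\qedhere
\]
\end{proof}

\appendix

\section{Elementary properties of wave packets}\label{app:elementary}

\begin{proof}[Proof of Lemma~\ref{lem:packets}]
The Fourier transform of $\phi_T(0)$ is
$e^{-ij\cdot\xi}\widehat\varphi(\xi-k)$. For fixed $k$, the numbers
$a_{(j,k)}$ are thus the Fourier coefficients of
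$\widehat f(\xi)\overline{\widehat\varphi(\xi-k)}$ on
$k+(-\pi,\pi)^2$. Parseval's identity gives
\[
\sum_j|a_{(j,k)}|^2
=\frac1{(2\pi)^2}\int|\widehat f(\xi)|^2|\widehat\varphi(\xi-k)|^2\dd\xi .
\]
Summing in $k$ shows that $A:f\mapsto(a_T)$ is an isometry from $L^2$
into $\ell^2(\ZZ^4)$. Therefore $A^*A$ is the identity and
$\|A^*\|\le1$. Since $A^*(c_T)=\sum_Tc_T\phi_T(0)$ and $U(t)$ is
unitary, this proves \eqref{eq:frame} and the first bound in
\eqref{eq:orthogonality}.

Galilean invariance gives $|\phi_T(s,x)|=|U(s)\varphi|(x-\ell_T(s))$.
The functions $U(s)\varphi$, $s\in I$, form a bounded set in the
Schwartz class, which proves \eqref{eq:decay}.

For the local bound, write $v=\sum_kv_k$ with
$v_k=\sum_jc_{(j,k)}\phi_{(j,k)}$. Since $\sum_jw_{(j,k)}\lesssim1$,
\eqref{eq:decay} and the Cauchy--Schwarz inequality give
$|v_k|^2\lesssim\sum_j|c_{(j,k)}|^2w_{(j,k)}$. Choose a Schwartz
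function $\psi$ with $|\psi|\ge1$ on $B(0,1)$ and $\widehat\psi$
supported in $B(0,1)$. The functions $\psi(\cdot-y)v_k(s)$ have
boundedly overlapping Fourier supports. Hence
\[
\int_{B(y,1)}|v(s)|^2\dd x
\lesssim\sum_k\int|\psi(x-y)|^2|v_k(s,x)|^2\dd x
\lesssim\sum_T|c_T|^2w_T(s,y),
\]
where the last step uses
$w_T(s,x)\lesssim\langle x-y\rangle^3w_T(s,y)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:overlap}]
Let $T-T'=(j,k)$. Every $x$ is at distance at least $\frac12|j+2sk|$
from one of the points $\ell_T(s)$ and $\ell_{T'}(s)$. The integrand
in \eqref{eq:overlap} is therefore $O(w(j+2sk))$. If $|j|\ge4|k|$, then
$|j+2sk|\ge|j|/2\gtrsim|T-T'|$ on $I$, and the claim follows.
Otherwise $|k|\gtrsim\langle T-T'\rangle$, and
\[
\int_\RR w(j+2sk)\dd s\le\frac1{2|k|}\int_\RR\langle\eta\rangle^{-3}\dd\eta
\lesssim\langle T-T'\rangle^{-1}.\qedhere
\]
\end{proof}

\end{document}
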